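\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\bA}{\mathsf{A}}
\newcommand{\bH}{\mathsf{H}}
\newcommand{\bK}{\mathsf{K}}
\newcommand{\bZ}{\mathsf{Z}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\eu}{\mathsf{eu}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}

\begin{document}

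\title{On Macdonald positivity for reflection groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The triangularity conditions that define Macdonald polynomials make sense for any finite complex reflection group $W$. We prove that their solutions have a canonical basis, indexed by the irreducible characters of $W$, with coefficients in $\Z_{\ge0}[q^{\pm1},t^{\pm1}]$. The basis consists of the characters of bigraded modules, which we obtain from simple modules of the rational Cherednik algebra by a hyperk\"ahler rotation. We also prove a hook formula and determine the Calogero--Moser families of $W$ in terms of its characters.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{A first introduction}

\subsubsection{}

The modified Macdonald polynomial $\Ht_\lambda$ may be viewed as a class function on the symmetric group $S_n$ with values in $\Q(q,t)$. Let $w\in S_n$ act on $\C^n$ and let $\chi^\mu$ denote the irreducible characters. Then $\Ht_\lambda$ is the unique solution of
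\begin{equation}\label{eq:typeA}
\begin{aligned}
\Ht_\lambda\,\det(1-qw)&\in\Span\{\chi^\mu,\ \mu\ge\lambda\}\,,\\
\Ht_\lambda\,\det(1-t^{-1}w)&\in\Span\{\chi^\mu,\ \mu\le\lambda\}
\end{aligned}
\end{equation}
in which the trivial character has coefficient $1$, see \cite{M,H2}.

Macdonald conjectured that the other coefficients, the $q,t$-Kostka polynomials, lie in $\Z_{\ge0}[q,t]$. Garsia and Haiman \cite{GH} proposed a bigraded module with character $\Ht_\lambda$. Haiman \cite{H1} proved both conjectures using the Hilbert scheme of points in the plane.

\subsubsection{}

The extension of this theory to other reflection groups is an old problem, see \cite[\S7.2]{H2}. The Hilbert scheme is a symplectic resolution of $(\fh\oplus\fh^*)/W$, where $\fh$ is the reflection representation. Apart from $S_n$, the only irreducible groups with such a resolution are the wreath products $G(\ell,1,n)$ and the group $G_4$, see \cite{GK,Go1,Be1}. For wreath products, positivity was conjectured in \cite{H2} and proved by Bezrukavnikov, Finkelberg, and Vologodsky \cite{BF}.

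In this paper we prove positivity for all finite complex reflection groups. This includes the Coxeter groups of types $D$, $E$, $F$, and $H$. No resolution is needed, because the argument takes place inside a single finite-dimensional vector space.

\subsubsection{}

The mechanism can be seen for $W=\{1,s\}$. The Cherednik algebra is generated by $s$ and by two elements $X,Y$ that anticommute with $s$ and satisfy $[Y,X]=2s$. For each sign $\epsilon$, it has a simple module with basis $v_0,v_1$, in which
\[
sv_0=\epsilon v_0\,,\qquad Xv_0=v_1\,,\qquad Yv_1=2\epsilon v_0\,,\qquad Xv_1=Yv_0=0\,.
\]
Make this basis orthogonal, with $|v_1|^2=2|v_0|^2$. Then $Y=\epsilon X^\dagger$, and so one of the operators
\begin{equation}\label{eq:rot1}
x=\frac{X+Y^\dagger}{\sqrt2}\,,\qquad y=\frac{Y-X^\dagger}{\sqrt2}
\end{equation}
vanishes. In particular, $x$ and $y$ commute. If $x$ has weight $q$ and $y$ has weight $t$, we get bigraded modules with characters
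\[
\Ht_{(2)}=1+q\sgn\,,\qquad \Ht_{(1,1)}=1+t\sgn\,.
\]
We will see that the substitution \eqref{eq:rot1} produces commuting operators, and a second grading, for every $W$.

\subsection{The reflection group setup}

\subsubsection{}

Let $\fh$ be a Hermitian vector space of dimension $r$ and let $W\subset U(\fh)$ be a finite group generated by reflections. We fix a conjugation-invariant function $c$ on the set of reflections such that
\[
c(s^{-1})=\overline{c(s)}\,.
\]
The basic example is $c=1$. The element $z=\sum_s c(s)\,s$ of the group algebra is central and self-adjoint. It acts in $\chi\in\Irr W$ by a real number $c(\chi)$, which we call the \emph{content} of $\chi$. For $S_n$ and $c=1$, this is the sum of the contents of the boxes of the Young diagram.

\subsubsection{}\label{s_families}

Let $\bK$ be the $\Q(q,t)$-span of $\Irr W$, and let $\langle f,\psi\rangle$ denote the coefficient of $\psi$ in $f\in\bK$. We set $p_k(w)=\tr_\fh w^k$. Join $\chi,\psi\in\Irr W$ by an edge if
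\begin{equation}\label{eq:edge}
c(\chi)=c(\psi)\quad\text{and}\quad \langle p_k\,\chi,\psi\rangle\ne0\ \text{ for some }k\ge1\,.
\end{equation}
We call the connected components of this graph \emph{families}.

For a family $\cF$ of content $c(\cF)$, let $\bK_\cF\subset\bK$ be the space of solutions of
\begin{equation}\label{eq:tri}
\begin{aligned}
f\,\det(1-qw)&\in\Span\{\psi,\ \psi\in\cF\text{ or }c(\psi)>c(\cF)\}\,,\\
f\,\det(1-t^{-1}w)&\in\Span\{\psi,\ \psi\in\cF\text{ or }c(\psi)<c(\cF)\}\,.
\end{aligned}
\end{equation}
All determinants are taken in $\fh$. The system \eqref{eq:tri} is overdetermined when two families have the same content. For $S_n$ and $c=1$, each family has one element and the solutions are those of \eqref{eq:typeA}, see Section \ref{s_Sn}.

The analog of Macdonald's scalar product is
\begin{equation}\label{eq:pairing}
(f,g)=\frac1{|W|}\sum_{w\in W}\big(f\det(1-qw)\big)^*\,g\,\det(1-t^{-1}w)\,,
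\end{equation}
where $f^*(w;q,t)=f(w^{-1};q^{-1},t^{-1})$.

\subsubsection{}

Consider the algebra
\[
\bA=\Sym(\fh\oplus\fh^*)\rtimes W\,,
\]
with $\fh$ in bidegree $(1,0)$ and $\fh^*$ in bidegree $(0,1)$. The character of a finite-dimensional bigraded $\bA$-module $M$ is $\sum_{m,n}\tr(w|M_{m,n})\,q^mt^n\in\bK$. Our main result is the following.

\begin{Theorem}\label{t_main}
For every $W$ and $c$, there are finite-dimensional bigraded $\bA$-modules $R_\chi$, $\chi\in\Irr W$, canonical up to a shift of the bigrading, whose characters $\Ht_\chi$ have the following properties.
\begin{enumerate}
\item[(1)] For each family $\cF$, the functions $\Ht_\chi$, $\chi\in\cF$, form a basis of $\bK_\cF$. In particular, $\bK_\cF$ has a basis with coefficients in $\Z_{\ge0}[q^{\pm1},t^{\pm1}]$.
\item[(2)] We have $\bK=\bigoplus_\cF\bK_\cF$, and this sum is orthogonal for \eqref{eq:pairing}.
\item[(3)] If $\cF=\{\chi\}$, then $R_\chi$ is the regular representation of $W$. Thus \eqref{eq:tri} has a unique solution $f$ with $\langle f,1\rangle=1$, and for all $\psi$
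\[
\langle f,\psi\rangle\in\Z_{\ge0}[q^{\pm1},t^{\pm1}]\,,\qquad \langle f,\psi\rangle\big|_{q=t=1}=\dim\psi\,.
\]
\end{enumerate}
\end{Theorem}

\noindent
The proof is completed in Section \ref{s_proof}.

\subsubsection{}

Macdonald's formula for the norm in terms of arms and legs also holds in general.

\begin{Theorem}\label{t_hook}
If $\{\chi\}$ is a family, there are integers $a_1,l_1,\dots,a_r,l_r$ such that, for a suitable shift of the bigrading,
\begin{align*}
\big\langle\Ht_\chi\det(1-qw),\chi\big\rangle&=\prod_{i=1}^r\big(1-q^{a_i+1}t^{-l_i}\big)\,,\\
\big\langle\Ht_\chi\det(1-t^{-1}w),\chi\big\rangle&=\prod_{i=1}^r\big(1-q^{a_i}t^{-l_i-1}\big)\,.
\end{align*}
Consequently, $(\Ht_\chi,\Ht_\chi)=\prod_i(1-q^{-a_i-1}t^{l_i})(1-q^{a_i}t^{-l_i-1})$.
\end{Theorem}

\subsubsection{}

Beyond wreath products, the closest earlier results known to us are the following. Ginzburg \cite{Gi} attached a bigraded regular representation of the Weyl group to each principal nilpotent pair in a semisimple Lie algebra, and Gordon \cite{Go3} used this to give another proof of positivity for $S_n$. Such pairs account for only a part of $\Irr W$. Losev \cite{Lo} constructed Procesi sheaves on $\Q$-factorial terminalizations of arbitrary symplectic quotient singularities. Neither construction is used below.

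\subsection{Overall plan of the proof}

\subsubsection{}

Let $x_1,\dots,x_r$ be an orthonormal basis of $\fh$ and let $y_1,\dots,y_r$ be the dual basis. Let $s_{ij}=y_i(sx_j)$ be the matrix of $s$, and define elements of the group algebra by
\begin{equation}\label{eq:sigma}
\sigma_{ij}=\sum_s c(s)\,(\delta_{ij}-s_{ij})\,s\,,\qquad
\theta=\sum_i\sigma_{ii}=\sum_sc(s)\,(1-\det s)\,s\,.
\end{equation}
In any unitary representation of $W$, we have $\sigma_{ij}^\dagger=\sigma_{ji}$.

The rational Cherednik algebra $\bH$ of Etingof and Ginzburg \cite{EG}, with zero Planck constant, is generated by $W$ and by elements $X_i,Y_i$ that transform like $x_i,y_i$ and satisfy
\begin{equation}\label{eq:cher}
[X_i,X_j]=[Y_i,Y_j]=0\,,\qquad [Y_i,X_j]=\sigma_{ij}\,.
\end{equation}
It has one grading, with $\deg X_i=1$ and $\deg Y_i=-1$. Its simple finite-dimensional graded modules $L(\chi)$ are indexed by $\Irr W$, see Appendix \ref{a_simple}.

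We give $L(\chi)$ the Hermitian form that minimizes the norm of the operators $X_i,Y_i$. The minimum satisfies one matrix equation. A trace identity turns this equation into the vanishing of a sum of squares, and the vanishing of the individual squares shows that the operators \eqref{eq:rot1} commute. They define $R_\chi$. In particular, $\Ht_\chi(q,q^{-1})$ is the graded character of $L(\chi)$.

\subsubsection{}

The resulting modules can be described without mentioning $\bH$. Call a nonzero finite-dimensional $\bA$-module $M$ \emph{stable} if $\tr_M\theta=0$ and $\tr_{M'}\theta<0$ for all nonzero proper submodules $M'$. Define its \emph{discriminant} by
\[
\delta(M)=\tr_M\Big(\sum_{i,j}\sigma_{ij}\sigma_{ji}-\theta^2\Big)\,.
\]
This number depends only on the character of $W$ in $M$.

\begin{Theorem}\label{t_stable}
Every stable $\bA$-module satisfies $\delta(M)\ge0$. Up to shift, there are exactly $|\Irr W|$ stable bigraded $\bA$-modules with $\delta(M)=0$. They are the modules $R_\chi$.
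\end{Theorem}

\subsubsection{}

The left-hand sides of \eqref{eq:tri} are the Euler characteristics of two Koszul complexes on the same space $R_\chi\otimes\Lambda^\bullet\fh$. We show that their Laplacians differ by $2(c(\chi)-c(\psi))$ on the $\psi$-isotypic part. This gives the inequalities in \eqref{eq:tri}.

When $c(\psi)=c(\chi)$, both complexes compute Ext groups over $\bH$. These vanish unless $L(\chi)$ and $L(\psi)$ have the same central character, that is, unless $\chi$ and $\psi$ lie in the same \emph{Calogero--Moser family}. Expanding to first order near $qt=1$, we get the last ingredient of Theorem \ref{t_main}.

\begin{Theorem}\label{t_fam}
The Calogero--Moser families are the connected components of the graph \eqref{eq:edge}.
\end{Theorem}

These families were found for the infinite series in \cite{GM,Be2}, and by computer for many exceptional groups in \cite{BT}. See \cite{BR} for their role in representation theory.

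\subsubsection{}

Each step has a model in differential geometry. In rank one, the rotation is part of Kronheimer's construction of ALE spaces \cite{Kr}. For wreath products, a rotation identifies Calogero--Moser spaces with quiver varieties, and Gordon \cite{Go2} used it to compare orders on $\Irr W$. We rotate the modules themselves. The sum of squares is a matrix version of the argument that makes harmonic metrics pluriharmonic \cite{Co,Si} and stable bundles hyperholomorphic \cite{V}. The inequality in Theorem \ref{t_stable} is an analog of Bogomolov's. Formula \eqref{eq:dirac} below is Ciubotaru's formula for the square of the Dirac operator \cite{Ci}.

\subsection{Examples}

\subsubsection{}

Let $W=W(E_8)$ and $c=1$. The character $p_1$ of $\fh$ has content $90$. The trivial character has content $120$, and all other contents are less than $90$. So $\{\fh\}$ is a family, and the first condition in \eqref{eq:tri} says that $\Ht_\fh\det(1-qw)$ is a combination of $1$ and $p_1$.

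The second condition is one linear equation. Its coefficients are given by the formulas of Solomon \cite{So} and Reiner--Shepler \cite{RS} for the multiplicities of $1$ and $\fh$ in $\Sym\fh\otimes\Lambda^\bullet\fh$. Solving it, we find
\[
\Ht_\fh=\frac{\prod_{d\in\{2,6,8,10,12,14,18\}}(1-q^d)}{\det(1-qw)}
\Big((t-q^{29})\,p_1(w)+(1-qt)\sum_{i=1}^8q^{m_i-1}\Big)\,,
\]
where $m_i=1,7,11,13,17,19,23,29$ are the exponents. By Theorem \ref{t_main}, this is the character of a bigrading of the regular representation. The pairs $(a_i,l_i)$ of Theorem \ref{t_hook} are $(28,1)$ and the seven pairs $(d-1,0)$.

\subsubsection{}

Let $W$ be dihedral of order $2m\ge6$ and let $c=1$. All characters other than $1$ and $\sgn$ form one family, of content $0$. For $\psi\ne\fh$ in this family, the elements $\sigma_{ij}$ vanish on $\psi$, and so $\Ht_\psi=\psi$. Up to a monomial, the remaining function is
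\[
\Ht_\fh=1+(q+t)\,p_1+qt\sgn\,.
\]
Indeed, the cyclic module with this character and socle $\sgn$ is stable, and it has zero discriminant because $\delta(1)=\delta(\sgn)=-2m^2$ and $\delta(\fh)=2m^2$. Its dimension is $6$ for all $m$. Thus the hypothesis in part (3) of Theorem \ref{t_main} is needed.

\subsection{Further directions}

When $|\cF|>1$, the equations \eqref{eq:tri} determine the space $\bK_\cF$, while the basis in it is singled out by Theorem \ref{t_stable}. We do not know how to compute this basis from the characters of $W$ alone. At $qt=1$, such a rule would give the graded characters of all $L(\chi)$, which Gordon asked for in \cite{Go1}. It would also be interesting to compare the modules $R_\chi$ with the constructions of \cite{Gi,Lo}.

\section{Cherednik relations from the quaternionic point of view}

\subsection{Forms with values in matrices}

\subsubsection{}

Let $M$ be a finite-dimensional $W$-module with an invariant positive Hermitian form. Let $\xi_i,\eta_i$ be the basis dual to the basis $x_i,y_i$ of $\fh\oplus\fh^*$. We call elements of
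\[
\End(M)\otimes\Lambda^\bullet(\xi_1,\dots,\xi_r,\eta_1,\dots,\eta_r)
\]
forms, and we write $\{B,B'\}=BB'+B'B$.

A $W$-equivariant collection of operators $X_i,Y_i$ is the same as a $W$-invariant $1$-form
\[
B=\sum_i X_i\,\xi_i+Y_i\,\eta_i\,.
\]
It defines an $\bA$-module if $B^2=0$. By \eqref{eq:cher}, it defines an $\bH$-module if
\[
B^2=\sigma\,,\qquad\text{where}\quad \sigma=\sum_{i,j}\sigma_{ij}\,\eta_i\xi_j\,.
\]

\subsubsection{}

We set $(T\otimes\alpha)^\sharp=T^\dagger\otimes\alpha^\sharp$, where $\alpha\mapsto\alpha^\sharp$ is the antilinear automorphism of the exterior algebra with $\xi_i^\sharp=-\eta_i$ and $\eta_i^\sharp=\xi_i$. This operation does not depend on the orthonormal basis, and it commutes with $W$. We have
\[
B^\sharp=\sum_iY_i^\dagger\,\xi_i-X_i^\dagger\,\eta_i\,,
\]
and, for all $1$-forms $B,B'$,
\begin{equation}\label{eq:sharp}
B^{\sharp\sharp}=-B\,,\qquad (BB')^\sharp=-B'^\sharp B^\sharp\,,\qquad\sigma^\sharp=\sigma\,.
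\end{equation}

For a $2$-form
\[
G=\sum_{i<j}\big(a_{ij}\,\xi_i\xi_j+b_{ij}\,\eta_i\eta_j\big)+\sum_{i,j}m_{ij}\,\eta_i\xi_j\,,
\]
we define
\[
\mu(G)=\sum_im_{ii}\,,\qquad |G|^2=\sum_{i<j}\big(|a_{ij}|^2+|b_{ij}|^2\big)+\sum_{i,j}|m_{ij}|^2\,,
\]
where $|T|^2=\tr TT^\dagger$. The form $G=\{B,B^\sharp\}$ satisfies $G^\sharp=G$ and has
\begin{equation}\label{eq:mij}
m_{ij}=[Y_i,Y_j^\dagger]+[X_j,X_i^\dagger]\,.
\end{equation}

\subsubsection{}

The trace over $M$ takes forms to scalar forms. We need two facts about it.

\begin{Lemma}\label{l_trace}
For any $1$-form $B$, we have $\tr B^4=0$. For any four $1$-forms,
\[
\tr\Big(\{B_1,B_2\}\{B_3,B_4\}+\{B_1,B_3\}\{B_2,B_4\}+\{B_1,B_4\}\{B_2,B_3\}\Big)=0\,.
\]
In particular,
\begin{equation}\label{eq:trG}
\tr\{B,B^\sharp\}^2=-2\tr\big(B^2(B^\sharp)^2\big)\,.
\end{equation}
\end{Lemma}

\begin{proof}
The forms $B$ and $B^3$ are odd, so $\tr(B\cdot B^3)=-\tr(B^3\cdot B)$. The second identity is the polarization of $\tr\{B,B\}^2=0$. For \eqref{eq:trG}, apply it to $B,B,B^\sharp,B^\sharp$.
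\end{proof}

\begin{Lemma}\label{l_squares}
If $G$ is a $2$-form and $\tr(GG^\sharp)=0$, then $|G|=|\mu(G)|$.
\end{Lemma}

\begin{proof}
The coefficients of $\xi_i\xi_j$, $\eta_i\eta_j$, and $\eta_i\xi_j$ in $G^\sharp$ are $b_{ij}^\dagger$, $a_{ij}^\dagger$, and $m_{ji}^\dagger$. Hence, for $i<j$, the coefficient of $\eta_i\xi_i\eta_j\xi_j$ in $\tr(GG^\sharp)$ is
\[
\tr\big(m_{ii}m_{jj}^\dagger+m_{jj}m_{ii}^\dagger\big)-|m_{ij}|^2-|m_{ji}|^2-|a_{ij}|^2-|b_{ij}|^2\,.
\]
The sum of these numbers over $i<j$ equals $|\mu(G)|^2-|G|^2$.
\end{proof}

\subsection{The rotation}

\subsubsection{}

Let $B$ and $C$ be invariant $1$-forms related by
\begin{equation}\label{eq:rot}
C=\frac{B+B^\sharp}{\sqrt2}\,,\qquad B=\frac{C-C^\sharp}{\sqrt2}\,.
\end{equation}
The coefficients of $C$ will be denoted by $x_i,y_i$. They are given by \eqref{eq:rot1} for each $i$.

\begin{Proposition}\label{p_rot}
The following conditions are equivalent:
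\begin{enumerate}
\item[(a)] $B^2=\sigma$ and $\mu(\{B,B^\sharp\})=0$;
\item[(b)] $B^2=\sigma$ and $\{B,B^\sharp\}=0$;
\item[(c)] $C^2=0$ and $\{C,C^\sharp\}=-2\sigma$.
\end{enumerate}
\end{Proposition}

\begin{proof}
If $B^2=\sigma$, then $(B^\sharp)^2=-\sigma=-B^2$ by \eqref{eq:sharp}. Lemma \ref{l_trace} gives
\[
\tr\{B,B^\sharp\}^2=2\tr B^4=0\,.
\]
So (a) and (b) are equivalent by Lemma \ref{l_squares}. Next, we have
\[
2C^2=B^2+(B^\sharp)^2+\{B,B^\sharp\}\,,\qquad \{C,C^\sharp\}=(B^\sharp)^2-B^2\,,
\]
which shows that (b) implies (c). Conversely, $C^2=0$ implies $(C^\sharp)^2=0$, and
\[
2B^2=C^2+(C^\sharp)^2-\{C,C^\sharp\}\,,\qquad \{B,B^\sharp\}=C^2-(C^\sharp)^2\,. \qedhere
\]
\end{proof}

\subsubsection{}

On the commutative side, one equation implies all the others only when the discriminant vanishes.

\begin{Proposition}\label{p_bog}
If $C^2=0$ and $\mu(\{C,C^\sharp\})=-2\theta$, then
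\[
\big|\{C,C^\sharp\}+2\sigma\big|^2=4\,\delta(M)\,.
\]
\end{Proposition}

\begin{proof}
Let $G=\{C,C^\sharp\}$. By \eqref{eq:trG} and Lemma \ref{l_squares}, we have $|G|^2=4\tr\theta^2$. The scalar product of $G$ and $\sigma$ equals
\[
\sum_{i,j}\tr(m_{ij}\sigma_{ji})=\sum_sc(s)\sum_{i,j}(\delta_{ji}-s_{ji})\tr(m_{ij}s)\,.
\]
The inner sum does not depend on the orthonormal basis, so we may assume that $s$ fixes $x_2,\dots,x_r$. It then equals $(1-\det s)\tr(m_{11}s)$. For $i>1$, the operators $x_i,y_i$ commute with $s$, and so $\tr(m_{ii}s)=0$ by \eqref{eq:mij}. Thus we may replace $m_{11}$ by $\mu(G)$, and the scalar product is $\tr(\mu(G)\theta)=-2\tr\theta^2$. Altogether,
\[
|G+2\sigma|^2=4\tr\theta^2-8\tr\theta^2+4|\sigma|^2=4\,\delta(M)\,. \qedhere
\]
\end{proof}

\subsubsection{}

We will also use the following standard identity. Let $\pi$ be the orthogonal projector onto a subspace that is invariant under all $X_i,Y_i$. Then, by \eqref{eq:mij},
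\begin{equation}\label{eq:sub}
\tr\big(\pi\,\mu(\{B,B^\sharp\})\big)=\sum_i\big|(1-\pi)X_i^\dagger\pi\big|^2+\big|(1-\pi)Y_i^\dagger\pi\big|^2\,.
\end{equation}
This is nonnegative. It vanishes exactly when the subspace is also invariant under the adjoint operators. The same applies to $C$.

\section{The modules $R_\chi$}

\subsection{Construction}

\subsubsection{}

By King's theorem, recalled in Appendix \ref{a_king}, the simple module $L(\chi)$ has an invariant Hermitian form for which condition (a) of Proposition \ref{p_rot} holds. The form is unique up to a scalar, and the graded pieces are orthogonal.

By condition (c), the $1$-form $C$ makes the same vector space a module over $\bA$. We denote this module by $R_\chi$. It is $\Z$-graded, with $\deg x_i=1$ and $\deg y_i=-1$. In what follows, a $\Z$-grading of an $\bA$-module always means a grading of this kind.

\begin{Proposition}\label{p_class}
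The modules $R_\chi$ are stable, pairwise nonisomorphic, and have $\delta=0$. Every stable $\Z$-graded $\bA$-module with $\delta=0$ is a shift of one of them.
\end{Proposition}

\begin{proof}
We have $\mu(\{C,C^\sharp\})=-2\theta$ on $R_\chi$. By \eqref{eq:sub}, every submodule $M'$ satisfies $\tr_{M'}\theta\le0$, with equality for $M'=R_\chi$. If equality holds, then $M'$ is invariant under the coefficients of $C$ and $C^\sharp$, and so it is an $\bH$-submodule of $L(\chi)$. This proves stability. Proposition \ref{p_bog} gives $\delta=0$.

Conversely, let $M$ be stable and $\Z$-graded, with $\delta(M)=0$. King's theorem provides a Hermitian form with $\mu(\{C,C^\sharp\})=-2\theta$, for which the grading is orthogonal. Condition (c) holds by Proposition \ref{p_bog}. Hence \eqref{eq:rot} makes $M$ a graded $\bH$-module satisfying (a).

By \eqref{eq:sub}, an $\bH$-submodule of $M$ is invariant under the adjoint operators, so it is a direct summand of $M$ as an $\bA$-module. A stable module is indecomposable. Therefore $M$ is simple over $\bH$, and it is a shift of some $L(\chi)$. Since the Hermitian forms on both sides are unique up to a scalar, the two constructions are mutually inverse on isomorphism classes.
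\end{proof}

\subsection{The second grading}

\subsubsection{Proof of Theorem \ref{t_stable}}

The inequality $\delta\ge0$ follows from King's theorem and Proposition \ref{p_bog}. A bigrading gives a $\Z$-grading, namely the difference of the two degrees. By Proposition \ref{p_class}, it remains to show that each $R_\chi$ has a bigrading, unique up to shift.

The torus $T=U(1)^2$ acts on $\bA$ by the automorphisms
\[
x_i\mapsto u_1x_i\,,\qquad y_i\mapsto u_2y_i\,.
\]
Twisting a module by such an automorphism preserves stability, the discriminant, and the $\Z$-grading. So $T$ acts on the finite set of isomorphism classes $\{R_\chi\}$. This action is trivial because $T$ is divisible.

The twist also preserves $\mu(\{C,C^\sharp\})$. By uniqueness of the Hermitian form, for every $u\in T$ there is a unitary operator $g$ on $R_\chi$ that commutes with $W$ and satisfies
\[
gx_ig^{-1}=u_1x_i\,,\qquad gy_ig^{-1}=u_2y_i\,.
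\]
Endomorphisms of a stable module are scalars. Hence the pairs $(u,g)$ form a central extension of $T$ by $U(1)$. This is a compact connected nilpotent Lie group, so it is a torus and the extension splits. A splitting is a bigrading of $R_\chi$, and two bigradings differ by a character of $T$. \qed

\subsubsection{}

The original $\Z$-grading is a splitting over the circle $u_1u_2=1$. We may therefore shift the bigrading so that $\Ht_\chi(q,q^{-1})$ is the graded character of $L(\chi)$. We do so from now on. In particular,
\begin{equation}\label{eq:spec}
\Ht_\chi(q,q^{-1})=\chi+O(q)\,.
\end{equation}
The bigraded pieces of $R_\chi$ are orthogonal. The element $\sum_ix_iy_i$ is central in $\bA$, so it acts on $R_\chi$ by a scalar. Since it has bidegree $(1,1)$,
\begin{equation}\label{eq:xy}
\sum_ix_iy_i=0\quad\text{on }R_\chi\,.
\end{equation}

\section{Triangularity}

\subsection{Four Koszul complexes}

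\subsubsection{}

Fix $\chi$ and let $M$ be the Hermitian space underlying both $L(\chi)$ and $R_\chi$. Let $\varepsilon_i$ be the exterior multiplication by $x_i$ in $\Lambda^\bullet\fh$ and let $\iota_i=\varepsilon_i^\dagger$. On $M\otimes\Lambda^\bullet\fh$ we have four $W$-equivariant differentials
\[
\partial_X=\sum X_i\iota_i\,,\qquad d_Y=\sum Y_i\varepsilon_i\,,\qquad
\partial_x=\sum x_i\iota_i\,,\qquad d_y=\sum y_i\varepsilon_i\,.
\]
By \eqref{eq:rot1},
\begin{equation}\label{eq:drot}
\partial_x=\frac{\partial_X+d_Y^\dagger}{\sqrt2}\,,\qquad d_y=\frac{d_Y-\partial_X^\dagger}{\sqrt2}\,.
\end{equation}
For a differential $d$, we write $\square(d)=\{d,d^\dagger\}$. This operator is nonnegative, and its kernel is isomorphic to the cohomology of $d$.

\begin{Proposition}\label{p_lap}
We have $\square(\partial_X)=\square(d_Y)$. If $\square$ denotes this operator, then on the $\psi$-isotypic part of $M\otimes\Lambda^\bullet\fh$
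\[
\square(\partial_x)=\square+c(\chi)-c(\psi)\,,\qquad
\square(d_y)=\square-c(\chi)+c(\psi)\,.
\]
\end{Proposition}

\begin{proof}
Using $\{\iota_i,\varepsilon_j\}=\delta_{ij}$, we compute
\begin{align*}
\square(\partial_X)&=\sum_iX_iX_i^\dagger+\sum_{i,j}[X_j^\dagger,X_i]\,\varepsilon_j\iota_i\,,\\
\square(d_Y)&=\sum_iY_i^\dagger Y_i+\sum_{i,j}[Y_j,Y_i^\dagger]\,\varepsilon_j\iota_i\,,\\
\{\partial_X,d_Y\}&=\sum_iX_iY_i+\sum_{i,j}\sigma_{ji}\,\varepsilon_j\iota_i\,.
\end{align*}
The double sums in the first two lines agree by \eqref{eq:mij}, because $\{B,B^\sharp\}=0$. Substituting $X_i=(x_i-y_i^\dagger)/\sqrt2$ and $Y_i=(y_i+x_i^\dagger)/\sqrt2$, we find
\[
\sum_i\big(X_iX_i^\dagger-Y_i^\dagger Y_i\big)=-\sum_i\big(x_iy_i+(x_iy_i)^\dagger\big)\,,
\]
which vanishes by \eqref{eq:xy}. This proves the first claim.

The operator $\sum_{i,j}(\delta_{ji}-s_{ji})\varepsilon_j\iota_i$ is the derivation of $\Lambda^\bullet\fh$ induced by $1-s\in\End\fh$. Since $s$ is a reflection, this derivation equals $1-s|_{\Lambda^\bullet\fh}$, as one sees in an eigenbasis of $s$. Therefore
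\begin{equation}\label{eq:dirac}
\{\partial_X,d_Y\}=\eu-\sum_sc(s)\,s\otimes s\,,\qquad \eu=\sum_iX_iY_i+z\,.
\end{equation}
The Euler element $\eu$ acts on $L(\chi)$ by $c(\chi)$, see Appendix \ref{a_simple}. So \eqref{eq:dirac} acts on the $\psi$-isotypic part by the real number $c(\chi)-c(\psi)$. It remains to expand the Laplacians of the operators \eqref{eq:drot}.
\end{proof}

\subsubsection{}

Let $\cH^i_{\chi\psi}$ be the multiplicity space of $\psi$ in the kernel of $\square$ on $M\otimes\Lambda^i\fh$. Proposition \ref{p_lap} has the following consequences for the $\psi$-isotypic part.
\begin{itemize}
\item If $c(\psi)<c(\chi)$, then $\partial_x$ is acyclic.
\item If $c(\psi)>c(\chi)$, then $d_y$ is acyclic.
\item If $c(\psi)=c(\chi)$, then the four Laplacians coincide, and $\cH^\bullet_{\chi\psi}$ is the cohomology of each of the four differentials.
\end{itemize}
The cohomology of $d_Y$ is an Ext group over $\bH$. By Appendix \ref{a_blocks}, the space $\cH^\bullet_{\chi\psi}$ vanishes unless $\chi$ and $\psi$ are in the same Calogero--Moser family.

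The operator $\square=\frac12(\square(\partial_x)+\square(d_y))$ preserves the bigrading of the factor $M=R_\chi$. We denote by $h^i_{\chi\psi}(q,t)$ the resulting bigraded dimension of $\cH^i_{\chi\psi}$.

\subsubsection{}

The differential $\partial_x$ is homogeneous if we give $\Lambda^i\fh$ the weight $q^i$, and $d_y$ is homogeneous if we give it the weight $t^{-i}$. Taking Euler characteristics, we obtain the following.

\begin{Proposition}\label{p_tri}
We have
\begin{alignat*}{2}
\Ht_\chi\det(1-qw)&\equiv\sum_{\psi}\sum_i(-q)^i\,h^i_{\chi\psi}\,\psi&&\mod\Span\{\psi,\ c(\psi)>c(\chi)\}\,,\\
\Ht_\chi\det(1-t^{-1}w)&\equiv\sum_{\psi}\sum_i(-t)^{-i}\,h^i_{\chi\psi}\,\psi&&\mod\Span\{\psi,\ c(\psi)<c(\chi)\}\,,
\end{alignat*}
where the sums are over $\psi$ in the Calogero--Moser family of $\chi$.
\end{Proposition}

\subsection{Families}

\subsubsection{}

Fix a value of the content. The matrices in this subsection are indexed by the characters with that content. We define
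\[
P=\sum_i(-q)^i\,h^i(q,q^{-1})\,,\qquad
P'=\sum_ii\,(-q)^i\,h^i(q,q^{-1})\,,\qquad
E_{\chi\psi}=\sum_{k\ge1}q^k\,\langle p_k\,\chi,\psi\rangle\,.
\]
By \eqref{eq:spec} and Proposition \ref{p_tri}, we have $P=1+O(q)$.

\begin{Lemma}\label{l_first}
We have $P'=-PE$.
\end{Lemma}

\begin{proof}
Put $t^{-1}=qe^{\tau}$. At $\tau=0$, the two left-hand sides in Proposition \ref{p_tri} coincide. So they involve only characters of content $c(\chi)$, and both equal $\sum_\psi P_{\chi\psi}\,\psi$. Since
\[
\frac{d}{d\tau}\log\det(1-qe^\tau w)\Big|_{\tau=0}=-\sum_{k\ge1}q^kp_k(w)\,,
\]
we get
\[
\Ht_\chi\det(1-t^{-1}w)-\Ht_\chi\det(1-qw)=-\tau\sum_{k\ge1}q^kp_k\sum_\phi P_{\chi\phi}\,\phi+O(\tau^2)\,.
\]
For $c(\psi)=c(\chi)$, the coefficient of $\psi$ on the left is $\sum_i(-q)^i(e^{i\tau}-1)\,h^i_{\chi\psi}$, which equals $\tau P'_{\chi\psi}+O(\tau^2)$.
\end{proof}

\subsubsection{Proof of Theorem \ref{t_fam}}

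Write $\chi\sim\psi$ if $\chi$ and $\psi$ lie in the same component of the graph \eqref{eq:edge}. The matrices $P$ and $P'$ are block diagonal with respect to the Calogero--Moser families. By Lemma \ref{l_first}, so is $E=-P^{-1}P'$. Hence $\chi\sim\psi$ implies that $\chi$ and $\psi$ are in the same Calogero--Moser family.

For the converse, we use the costandard modules $\nabla(\chi)$ and the notation of Appendix \ref{a_cher}. By Appendix \ref{a_blocks}, it suffices to show that every composition factor $L(\psi)[d]$ of $\nabla(\chi)$ has $\psi\sim\chi$. Suppose not, and let $d\ge1$ be the smallest shift in any counterexample.

We claim that for all $\chi\not\sim\psi$ and all $e\le d$,
\begin{equation}\label{eq:claim}
\dim H^i(L(\chi))_{\psi,e}=
\begin{cases}
[\nabla(\chi):L(\psi)[d]]\,,& e=d,\ i=1\,,\\
0\,,&\text{otherwise}\,.
\end{cases}
\end{equation}
This is clear for $e<0$, and we argue by induction on $e$. Let $Q=\nabla(\chi)/L(\chi)$. Since $H^\bullet(\nabla(\chi))=\chi$, we have
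\[
H^i(L(\chi))_{\psi,e}=H^{i-1}(Q)_{\psi,e}\,.
\]
The module $Q$ has a finite filtration in which each quotient either is $L(\phi)[e']$ with $1\le e'\le e$, or is concentrated in degrees $>e$. Quotients of the second kind do not contribute in degree $e$.

If $\phi\sim\chi$, then $\phi\not\sim\psi$, and $L(\phi)[e']$ does not contribute, by induction. If $\phi\not\sim\chi$, then $e'=e=d$ by minimality of $d$. In this case, the degree $d$ part of the Koszul complex of $L(\phi)[d]$ is one copy of $\phi$ in cohomological degree $0$. This proves \eqref{eq:claim}.

The coefficient of $q^e$ in $q^ih^i_{\chi\psi}(q,q^{-1})$ is the left-hand side of \eqref{eq:claim}. So $P_{\chi\phi}=O(q^d)$ whenever $\chi\not\sim\phi$. Since $E=O(q)$, for $\chi\not\sim\psi$ we get
\[
(PE)_{\chi\psi}=\sum_{\phi\sim\psi}P_{\chi\phi}E_{\phi\psi}=O(q^{d+1})\,.
\]
In the minimal counterexample, $\chi$ and $\psi$ have the same content, and the coefficient of $q^d$ in $P'_{\chi\psi}$ is nonzero by \eqref{eq:claim}. This contradicts Lemma \ref{l_first}. \qed

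\subsection{Proof of Theorem \ref{t_main}}\label{s_proof}

\subsubsection{}

By Proposition \ref{p_tri} and Theorem \ref{t_fam}, we have $\Ht_\chi\in\bK_\cF$ for $\chi\in\cF$. By \eqref{eq:spec}, the functions $\Ht_\chi$, $\chi\in\Irr W$, form a basis of $\bK$.

To bound $\dim\bK_\cF$, consider the linear forms
\[
f\mapsto\begin{cases}
\langle f\det(1-qw),\psi\rangle\,,&c(\psi)\le c(\cF)\,,\\
\langle f\det(1-t^{-1}w),\psi\rangle\,,&c(\psi)>c(\cF)\,.
\end{cases}
\]
Their matrix has entries in $\Z[q,t^{-1}]$ and equals the identity at $q=t^{-1}=0$. So they are coordinates on $\bK$. All coordinates with $\psi\notin\cF$ vanish on $\bK_\cF$. Hence $\dim\bK_\cF\le|\cF|$. This proves (1) and the decomposition in (2).

\subsubsection{}

Let $f\in\bK_\cF$ and $g\in\bK_{\cF'}$, where $\cF\ne\cF'$. By \eqref{eq:tri} and the orthogonality of characters, $(f,g)\ne0$ implies $c(\cF)<c(\cF')$. We can also write
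\[
(f,g)=\frac{(qt)^{-r}}{|W|}\sum_w\big(f\det(1-t^{-1}w)\big)^*\,g\,\det(1-qw)\,,
\]
which gives the opposite inequality. This proves (2).

\subsubsection{}

Suppose $\cF=\{\chi\}$. As in the proof of Lemma \ref{l_first}, we have
\[
\Ht_\chi(w;q,q^{-1})\,\det(1-qw)=P_{\chi\chi}(q)\,\chi(w)\,.
\]
Taking $w=1$, we see that $(1-q)^r$ divides $P_{\chi\chi}$. For $w\ne1$, the determinant vanishes at $q=1$ to order less than $r$, and so $\Ht_\chi(w;1,1)=0$. Thus $R_\chi$ is a multiple of the regular representation. Since simple $\bH$-modules have dimension at most $|W|$, part (3) follows. \qed

\subsection{Arms and legs}

\subsubsection{}

A class in $\Ext^1_\bH(L(\chi),L(\chi))$ is a first-order deformation of $B$. It is represented by an invariant $1$-form $\Phi$ with $\{B,\Phi\}=0$, taken modulo the forms $[B,S]$ with $S\in\End_W(M)$. Let $\cE$ be the space of invariant $1$-forms $\Phi$ such that
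\[
\{B,\Phi\}=\{B^\sharp,\Phi\}=0\,.
\]

\begin{Lemma}\label{l_harm}
The map $\cE\to\Ext^1_\bH(L(\chi),L(\chi))$ is surjective. The space $\cE$ is spanned by forms $\Phi=\sum_i\alpha_i\xi_i+\beta_i\eta_i$ in which all $\beta_i\in\End(R_\chi)$ are homogeneous of the same bidegree.
\end{Lemma}

\begin{proof}
Choose a representative $\Phi$ orthogonal to all $[B,S]$, and let $G=\{B^\sharp,\Phi\}$. The operator
\[
\mu(G)=\sum_i[\alpha_i,X_i^\dagger]+[\beta_i,Y_i^\dagger]
\]
lies in $\End_W(M)$. By the choice of $\Phi$, it is also orthogonal to $\End_W(M)$, so it vanishes. We have $G^\sharp=\{B,\Phi^\sharp\}$, and Lemma \ref{l_trace} gives
\[
\tr(GG^\sharp)=-\tr\big(\{B^\sharp,B\}\{\Phi,\Phi^\sharp\}\big)-\tr\big(\{B^\sharp,\Phi^\sharp\}\{\Phi,B\}\big)=0\,.
\]
Hence $G=0$ by Lemma \ref{l_squares}.

The equations of $\cE$ are equivalent to $\{C,\Phi\}=\{C^\sharp,\Phi\}=0$. Give $\xi_i$ the bidegree $(-1,0)$ and $\eta_i$ the bidegree $(0,-1)$. Then $C$ and $C^\sharp$ are homogeneous, so $\cE$ is bigraded.
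\end{proof}

\subsubsection{Proof of Theorem \ref{t_hook}}

We work in $\Hom_W(\chi,M\otimes\Lambda^\bullet\fh)$, where $d_Y$ and $d_y$ have the same Laplacian. A vector that is closed for both differentials is exact for one of them if and only if its harmonic projection vanishes. So it is exact for both or for neither.

For $\Phi\in\cE$, the operator $\beta=\sum_i\beta_i\varepsilon_i$ anticommutes with $d_Y$ and with $d_y$. On the cohomology of $d_Y$, it acts as the connecting homomorphism of the extension defined by $\Phi$.

By Theorem \ref{t_main}, we have $\dim L(\chi)=|W|$, so Lemma \ref{l_smooth} applies. It shows that $\cH^\bullet_{\chi\chi}$ has dimension $2^r$ and that $\cH^0_{\chi\chi}$ is spanned by one vector $v$. We shift the bigrading so that $v$ has bidegree $(0,0)$. By Lemmas \ref{l_harm} and \ref{l_smooth}, there are homogeneous elements of $\cE$ whose operators $\beta^1,\dots,\beta^r$ generate the cohomology of $d_Y$ from $v$ as an exterior algebra. Let $(a_i,-l_i)$ be the bidegree of the coefficients of $\beta^i$.

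For $I\subset\{1,\dots,r\}$, let $\beta^I$ be the ordered product of the corresponding operators. If $|I|+|J|=r$, the class of $\beta^J\beta^Iv$ is nonzero exactly when $J$ is the complement of $I$. This holds for $d_Y$, and hence for $d_y$. The operators $\beta^J$ act on the cohomology of $d_y$. Therefore the $2^r$ classes $\beta^Iv$ are linearly independent there, and they form a basis. It follows that
\[
\sum_iu^i\,h^i_{\chi\chi}(q,t)=\prod_{i=1}^r\big(1+u\,q^{a_i}t^{-l_i}\big)\,.
\]
By Proposition \ref{p_tri}, the substitutions $u=-q$ and $u=-t^{-1}$ give the two products in the theorem. The formula for the norm follows, since $\chi$ is the only character that occurs in both factors of \eqref{eq:pairing}. \qed

\section{Example: the symmetric group}\label{s_Sn}

\subsection{Macdonald polynomials}

The results of this section are due to Haiman \cite{H1}. We include them to show that our modules are those of Garsia and Haiman when $W=S_n$, $\fh=\C^n$, and $c=1$.

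The number $p_k(w)$ is the total length of the cycles of $w$ whose length divides $k$. By the Murnaghan--Nakayama rule, $\langle p_k\chi^\lambda,\chi^\mu\rangle\ne0$ implies that $\lambda$ and $\mu$ are obtained from the same partition by adding rim hooks of the same size. Such a hook is determined by the sum of its contents. So every family has one element.

The content is strictly increasing in the dominance order. Hence the solution of \eqref{eq:typeA} solves \eqref{eq:tri}. By Theorem \ref{t_main}, it is the character of $R_\lambda$, up to a monomial.

\subsection{Garsia--Haiman modules}

\subsubsection{}

For any $W$ and any orthonormal basis, condition (c) of Proposition \ref{p_rot} includes the equation
\[
[x_1^\dagger,x_1]+[y_1^\dagger,y_1]=2\sigma_{11}\,.
\]
The orthogonal complement of $\fh R_\chi+\fh^*R_\chi$ is a $W$-submodule killed by $x_1^\dagger$ and $y_1^\dagger$. So $\sigma_{11}\ge0$ on it. Similarly, $\sigma_{11}\le0$ on the socle.

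Now let $W=S_n$, and suppose that $\chi^\nu$ occurs in this complement. Take $x_1$ proportional to the indicator function of a subset $I$ of size $\nu_1$. Then $\sigma_{11}$ is a positive multiple of $\sum_{i\in I,j\notin I}(ij)$. The restriction of $\chi^\nu$ to the stabilizer of $I$ contains $\chi^{(\nu_1)}\boxtimes\chi^{(\nu_2,\nu_3,\dots)}$. Comparing contents, we see that the sum acts on this summand by $\nu_1-n$. Therefore $\nu=(n)$. In the same way, the socle contains only the sign character.

\subsubsection{}

Since $R_\lambda$ is the regular representation, it is generated by its invariant vector and has a one-dimensional socle. So it is isomorphic to the span of the derivatives of an alternating polynomial $D$ in $n$ pairs of variables.

Return to the standard basis of $\C^n$. The $S_n$-invariant polynomials of positive degree kill $R_\lambda$. Together with $x_n$ and $y_n$, they generate the $S_{n-1}$-invariant polynomials. Hence $R_\lambda^{S_{n-1}}=\C[x_n,y_n]/J$, where $J$ is a monomial ideal of colength $n$.

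By symmetry, $J$ kills $D$ in each pair of variables. So $D$ is proportional to the determinant $\det(x_i^ay_i^b)$, where $x^ay^b$ runs over the monomials outside $J$. The modules $R_\lambda$ are pairwise nonisomorphic, so every $J$ occurs. Thus the derivatives of each such determinant span a space of dimension $n!$, which is the $n!$ theorem.

\appendix

\section{Appendix}

\subsection{King's theorem}\label{a_king}

Let $M$ be a finite-dimensional $W$-module with an invariant $1$-form $B$. By a submodule we mean a subspace invariant under $W$ and under the coefficients of $B$. Let $\vartheta$ be a central self-adjoint element of $\C W$. Suppose that $\tr_M\vartheta=0$ and that $\tr_{M'}\vartheta<0$ for all nonzero proper submodules $M'$. Then $M$ has a $W$-invariant positive Hermitian form such that
\[
\mu(\{B,B^\sharp\})=-2\vartheta\,,
\]
and this form is unique up to a scalar.

This is King's theorem \cite{Ki} for the McKay quiver of $\fh\oplus\fh^*$. See \cite{AG} for real stability parameters. We use it for $\vartheta=0$, where the hypothesis says that $M$ is simple, and for $\vartheta=\theta$. If $M$ is graded, the grading circle preserves the equation. By uniqueness and compactness, it acts by unitary operators.

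\subsection{Cherednik algebras}\label{a_cher}

\subsubsection{}\label{a_simple}

The following facts may be found in \cite{EG,Go1,BR}. As a vector space, $\bH=\C[X]\otimes\C W\otimes\C[Y]$. The algebra $\bH$ is finite over its center $\bZ$, and $\bZ$ contains $\C[X]^W$, $\C[Y]^W$, and $\eu$.

The standard and costandard modules are
\[
\Delta(\chi)=\bH\otimes_{\C[Y]\rtimes W}\chi\,,\qquad
\nabla(\chi)=\Hom^{\mathrm{gr}}_{\C[X]\rtimes W}(\bH,\chi)\,.
\]
Both have graded character $\chi/\det(1-qw)$, and so they have the same composition factors. The module $\Delta(\chi)$ has a unique simple graded quotient $L(\chi)$, which embeds in $\nabla(\chi)$.

The modules $L(\chi)$ are finite-dimensional, and they remain simple and pairwise nonisomorphic when we forget the grading. Every simple finite-dimensional graded module is a shift $L(\chi)[d]$, where $d$ denotes the lowest degree. The common kernel of the operators $Y_i$ in $L(\chi)$ is $L(\chi)_0=\chi$. In particular, $\eu$ acts by $c(\chi)$.

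\subsubsection{}\label{a_blocks}

For a graded module $N$, let $H^i(N)$ be the cohomology of $d_Y$ on $N\otimes\Lambda^\bullet\fh$, where $\Lambda^i\fh$ has degree $i$. Let $H^i(N)_{\psi,e}$ be the multiplicity space of $\psi$ in degree $e$. The Koszul resolution gives
\[
\bigoplus_eH^i(N)_{\psi,e}=\Ext^i_\bH(\Delta(\psi),N)\,.
\]
The module $\nabla(\chi)$ is cofree over $\C[Y]$, so $H^\bullet(\nabla(\chi))=H^0(\nabla(\chi))=\chi$.

Homogeneous central elements of nonzero degree kill every $L(\chi)$. Those of degree zero act on $\Delta(\psi)$ by the same scalars as on $L(\psi)$. Hence $\Ext^\bullet_\bH(\Delta(\psi),L(\chi))=0$ unless $\chi$ and $\psi$ are in the same Calogero--Moser family.

The Calogero--Moser families are the classes of the equivalence relation generated by the condition that a shift of $L(\psi)$ occurs in $\nabla(\chi)$. Indeed, they are the blocks of a finite-dimensional graded quotient of $\bH$, the restricted Cherednik algebra \cite{Go1}. Blocks are generated by nonsplit extensions of simple modules. A nonsplit extension of $L(\chi)$ by $L(\psi)[d]$ is a quotient of $\Delta(\chi)$ if $d\ge0$, and is a submodule of $\nabla(\psi)[d]$ if $d<0$.

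\subsubsection{}

Every simple $\bH$-module has dimension at most $|W|$. If equality holds, then at the corresponding maximal ideal $\bZ$ is regular of dimension $2r$ and $\bH$ is an Azumaya algebra, see \cite{EG,BG}. We need the following consequence, compare \cite{Be3}.

\begin{Lemma}\label{l_smooth}
Suppose $L=L(\chi)$ has dimension $|W|$. Then $\Ext^\bullet_\bH(L,L)$ is an exterior algebra on $2r$ generators of degree one. The module $\Ext^\bullet_\bH(\Delta(\chi),L)$ is its quotient by $r$ of the generators.
\end{Lemma}

\begin{proof}
Choose homogeneous regular parameters $z_1,\dots,z_{2r}$ at the maximal ideal of $\bZ$ that kills $L$. Those of degree $\le0$ kill $\Delta(\chi)$. This module is free of finite rank over $\C[X]^W$, so its support has dimension $r$ at every point. Hence at least $r$ of the parameters have positive degree. Exchanging $X$ and $Y$, we see that at least $r$ have negative degree. So there are exactly $r$ of each kind.

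Over the completion $\C[[z_1,\dots,z_{2r}]]$, the algebra $\bH$ is a matrix algebra, and $L$ corresponds to the residue field. Since $\Hom_\bH(\Delta(\chi),L)=\C$, the module $\Delta(\chi)$ corresponds to a cyclic module. This module has dimension $r$ and is killed by the $r$ negative parameters, so it is the quotient by these parameters. Both claims now follow from Koszul resolutions.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} L.~\'Alvarez-C\'onsul and O.~Garc\'ia-Prada, \emph{Hitchin--Kobayashi correspondence, quivers, and vortices}, Comm. Math. Phys. \textbf{238} (2003).

\bibitem{Be1} G.~Bellamy, \emph{On singular Calogero--Moser spaces}, Bull. London Math. Soc. \textbf{41} (2009).

\bibitem{Be2} G.~Bellamy, \emph{The Calogero--Moser partition for $G(m,d,n)$}, Nagoya Math. J. \textbf{207} (2012).

\bibitem{Be3} G.~Bellamy, \emph{Endomorphisms of Verma modules for rational Cherednik algebras}, Transform. Groups \textbf{19} (2014).

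\bibitem{BF} R.~Bezrukavnikov and M.~Finkelberg, \emph{Wreath Macdonald polynomials and the categorical McKay correspondence}, with an appendix by V.~Vologodsky, Camb. J. Math. \textbf{2} (2014).

\bibitem{BR} C.~Bonnaf\'e and R.~Rouquier, \emph{Cherednik algebras and Calogero--Moser cells}, arXiv:1708.09764.

\bibitem{BT} C.~Bonnaf\'e and U.~Thiel, \emph{Computational aspects of Calogero--Moser spaces}, Selecta Math. \textbf{29} (2023).

\bibitem{BG} K.~Brown and K.~Goodearl, \emph{Homological aspects of Noetherian PI Hopf algebras and irreducible modules of maximal dimension}, J. Algebra \textbf{198} (1997).

\bibitem{Ci} D.~Ciubotaru, \emph{Dirac cohomology for symplectic reflection algebras}, Selecta Math. \textbf{22} (2016).

\bibitem{Co} K.~Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. \textbf{28} (1988).

\bibitem{EG} P.~Etingof and V.~Ginzburg, \emph{Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. \textbf{147} (2002).

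\bibitem{GH} A.~Garsia and M.~Haiman, \emph{A graded representation model for Macdonald's polynomials}, Proc. Nat. Acad. Sci. USA \textbf{90} (1993).

\bibitem{Gi} V.~Ginzburg, \emph{Isospectral commuting variety, the Harish-Chandra $\mathcal D$-module, and principal nilpotent pairs}, Duke Math. J. \textbf{161} (2012).

\bibitem{GK} V.~Ginzburg and D.~Kaledin, \emph{Poisson deformations of symplectic quotient singularities}, Adv. Math. \textbf{186} (2004).

\bibitem{Go1} I.~Gordon, \emph{Baby Verma modules for rational Cherednik algebras}, Bull. London Math. Soc. \textbf{35} (2003).

\bibitem{Go2} I.~Gordon, \emph{Quiver varieties, category $\mathcal O$ for rational Cherednik algebras, and Hecke algebras}, Int. Math. Res. Pap. (2008).

\bibitem{Go3} I.~Gordon, \emph{Macdonald positivity via the Harish-Chandra $D$-module}, Invent. Math. \textbf{187} (2012).

\bibitem{GM} I.~Gordon and M.~Martino, \emph{Calogero--Moser space, restricted rational Cherednik algebras and two-sided cells}, Math. Res. Lett. \textbf{16} (2009).

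\bibitem{H1} M.~Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem{H2} M.~Haiman, \emph{Combinatorics, symmetric functions, and Hilbert schemes}, Current Developments in Mathematics 2002, International Press, 2003.

\bibitem{Ki} A.~King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994).

\bibitem{Kr} P.~Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. \textbf{29} (1989).

\bibitem{Lo} I.~Losev, \emph{Derived equivalences for symplectic reflection algebras}, Int. Math. Res. Not. (2021).

\bibitem{M} I.~G.~Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem{RS} V.~Reiner and A.~Shepler, \emph{Invariant derivations and differential forms for reflection groups}, Proc. London Math. Soc. \textbf{119} (2019).

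\bibitem{Si} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992).

\bibitem{So} L.~Solomon, \emph{Invariants of finite reflection groups}, Nagoya Math. J. \textbf{22} (1963).

\bibitem{V} M.~Verbitsky, \emph{Hyperholomorphic bundles over a hyper-K\"ahler manifold}, J. Algebraic Geom. \textbf{5} (1996).

\end{thebibliography}

\end{document}
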